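# Sharp Wasserstein error bounds for finite volume approximations of degenerate gradient flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the implicit upstream finite volume scheme for aggregation–diffusion equations converges at the rate $\sqrt h+\sqrt\tau$ in the quadratic Wasserstein distance, and that this rate is optimal. The result holds in every dimension, on unstructured meshes, and with no relation between $h$ and $\tau$. It allows vacuum and assumes no regularity of the solution. The diffusion may degenerate, and the hard congestion constraint is included. For the variational scheme of Cancès, Gallouët and Todeschi we prove unconditional convergence, with a rate, for linear and porous medium diffusion. We also show that this scheme can converge to a wrong limit when the diffusion is strongly degenerate. The main tool is an approximate evolution variational inequality for the discrete solution, derived from Minkowski's mixed volume inequality.

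## 1. Introduction

We consider the Wasserstein gradient flow

$$\partial_t\varrho=\operatorname{div}\big(\varrho\,\nabla(U'(\varrho)+V+W*\varrho)\big)\quad\text{in }\Omega,\tag{1}$$

with no-flux boundary conditions. Two-point finite volumes with upstream mobility preserve its positivity, mass and energy decay [2, 6]. Cancès, Gallouët and Todeschi [5] study two time discretizations of this method: the backward Euler scheme and a variational, linearized JKO scheme. Both are designed for general energies and for densities that vanish. We estimate their error in that setting.

**Previous convergence results.**

- The variational scheme is shown in [5] to converge, without a rate, for the linear Fokker–Planck equation with data bounded away from zero.
- For the Euler scheme with nonlinear diffusion, Bailo, Carrillo, Murakawa and Schmidtchen [3] prove convergence in one dimension by compactness. They note that the method gives no rate. See [10, 12] for related schemes.
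- Hraivoronska and Santambrogio [11] prove convergence of the JKO scheme on a regular grid, for nonlinear diffusion and crowd motion, when $h/\tau\to0$. They leave the rate open.

**Previous rates.**

- Without space discretization, the JKO scheme has error $O(\sqrt\tau)$ for data of finite energy [1, Chapter 4].
- Without diffusion, Delarue, Lagoutière and Vauchelet [7] obtain order $1/2$ in Wasserstein distance for upwind schemes.
- For linear equations on unstructured meshes, order $1/2$ in transport distances holds uniformly in the viscosity, even with rough velocities. The order is one in $h$ at fixed viscosity [17, 20].
- For monotone difference schemes for degenerate convection–diffusion equations, Karlsen, Risebro and Storrøsten [13] obtain $O(h^{2/(19+d)})$. They use the stronger $L^1_{\rm loc}$ norm and allow nonlinear fluxes.
- Rates are also known for finite elements applied to pure degenerate diffusion [19], and for Lagrangian schemes when the solution is smooth [16].

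**What is new.** To my knowledge, no rate was known for either scheme of [5] for nonsmooth solutions with degenerate diffusion. Theorem 1 gives the optimal rate for the Euler scheme, a fully discrete counterpart of the estimate in [1]. Theorem 2 treats the variational scheme. Theorem 3 proves optimality and shows that the variational scheme is less robust than the Euler scheme.

Discrete transport metrics need not converge to $W_2$ on general meshes [9], so we work with $W_2$ itself. We transport the discrete solution, viewed as a sum of Dirac masses, to the exact solution. The two-point Laplacian of the Brenier potential then dominates a mixed volume of a mesh cell and its Laguerre cell. Minkowski's inequality takes the place of the trace–determinant inequality behind McCann's displacement convexity [15].

Laguerre cells were used to discretize McCann's functionals in [4]. A related discrete arithmetic–geometric mean inequality was used for isoperimetry in [18].

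## 2. Setting and results

### The equation

Let $\Omega\subset\mathbb R^d$ be a bounded open convex polytope and $\mathcal P$ the set of probability measures on $\overline\Omega$. Let $V,W\in C^2(\mathbb R^d)$, with $W$ even. Put

$$\mathcal F(\mu)=\int V\,d\mu+\tfrac12\int W*\mu\,d\mu,\qquad \Phi[\mu]=V+W*\mu .$$

Fix $\lambda\in\mathbb R$ such that, for every coupling $\gamma$ of any $\mu,\nu\in\mathcal P$,

$$\mathcal F(\nu)\ge\mathcal F(\mu)+\int\nabla\Phi[\mu](x)\cdot(y-x)\,d\gamma+\frac\lambda2\int|y-x|^2d\gamma.\tag{2}$$

Such a $\lambda$ exists by Taylor's formula. One can take $\lambda>0$ if $V$ is uniformly convex and $W$ is convex.

Let $U:[0,\infty)\to(-\infty,\infty]$ be convex, lower semicontinuous and superlinear. Assume that $U(0)=0$ and that $U(s)<\infty$ for some $s>1/|\Omega|$. Assume McCann's condition: $s\mapsto s^dU(s^{-d})$ is convex. We set $U=\infty$ on $(-\infty,0)$. The main examples are

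- $U_1=s\log s-s$;
- $U_m=s^m/(m-1)$ for $1<m<\infty$;
- $U_\infty$, equal to $0$ on $[0,1]$ and $\infty$ elsewhere, with $|\Omega|>1$. This is the crowd motion model of [14].

Put $\mathcal U(\nu)=\int_\Omega U(\nu)\,dx$ if $\nu$ has a density, and $\mathcal U(\nu)=\infty$ otherwise. Let $\mathcal E=\mathcal U+\mathcal F$. We take $\varrho_0\in\mathcal P$ with

$$A:=\mathcal U(\varrho_0)-|\Omega|\,U(1/|\Omega|)<\infty .$$

The solution $\varrho_t$ of (1) is the unique gradient flow of $\mathcal E$ starting from $\varrho_0$ [1, Theorem 11.2.1].

### The mesh

We use admissible meshes as in [5, 8]. The cells $K$ are convex polytopes partitioning $\Omega$, with distinct centres $x_K\in\overline\Omega$. A face $\sigma$ of $K$ has measure $|\sigma|$, barycentre $x_\sigma$ and outer normal $n_{K\sigma}$. For an interior face $\sigma=K|L$ we require $x_L-x_K=d_\sigma n_{K\sigma}$ with $d_\sigma>0$, and we set $a_\sigma=|\sigma|/d_\sigma$.

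Let $h_K=\operatorname{diam}K$ and $h=\max h_K$. We assume that, for some $\zeta\ge1$, every cell and its interior faces satisfy

$$h_K/\zeta\le d_\sigma\le\zeta h_K,\qquad \operatorname{dist}(x_K,K)\le\zeta h_K,\qquad h_K|\partial K|\le\zeta|K|.\tag{3}$$

Quasi-uniformity is not required. Below, $\sum_\sigma$ runs over interior faces $\sigma=K|L$, and $\sum_L$ runs over the neighbours of a given cell $K$. Sums over $\sigma\subset\partial K$ include boundary faces.

### The schemes

We identify a vector $\rho^n\ge0$ with a piecewise constant density and put $\mu^n=\sum_K|K|\rho_K^n\delta_{x_K}$. Let $\rho^0$ consist of the cell averages of $\varrho_0$. Fix $\vartheta\in[0,1]$, and set

$$\Phi^n=\Phi[\vartheta\mu^n+(1-\vartheta)\mu^{n-1}],\qquad \Phi_K^n=\Phi^n(x_K).$$

Both schemes use the conservation law

$$|K|(\rho_K^n-\rho_K^{n-1})+\tau\sum_La_\sigma\Big(\rho_K^n(\phi_K^n-\phi_L^n)^+-\rho_L^n(\phi_L^n-\phi_K^n)^+\Big)=0.\tag{4}$$

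The Euler scheme closes it with

$$\phi_K^n-\Phi_K^n\in\partial U(\rho_K^n).\tag{E}$$

The variational scheme closes it with

$$\phi_K^n+\frac\tau2(w_K^n)^2=U'(\rho_K^n)+\Phi_K^n,\qquad (w_K^n)^2:=\frac1{|K|}\sum_La_\sigma\big((\phi_K^n-\phi_L^n)^+\big)^2.\tag{L}$$

Solutions of (E) always exist (see the end of Section 3). For strictly convex discrete energies, (L) is shown to be well posed in [5]. Our estimates hold for every solution.

### Results

We need one of the following two hypotheses.

**(H1)** *Diffusion at high density.* For some $c_0>0$ and $M_0\ge1/|\Omega|$, the function $U(s)-c_0s\log s$ is convex on $[M_0,\infty)$.

**(H2)** *Bounded data and no drift into the wall.* We have $\varrho_0\le M_0$, and $\nabla\Phi[\mu]\cdot n\ge0$ on $\partial\Omega$ for all $\mu\in\mathcal P$.

**Theorem 1.** *Assume (H1) or (H2), and let $T>0$. For every mesh satisfying (3) and every $\tau>0$, every solution of the Euler scheme satisfies*

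$$\max_{n\tau\le T}W_2(\rho^n,\varrho_{n\tau})\le C\big(\sqrt h+\sqrt\tau\big).$$

*The constant depends only on $\Omega,\zeta,V,W,\lambda,T$, an upper bound for $A$, and the constants in the chosen hypothesis. It does not otherwise depend on $U$. If (H1) holds and $\lambda>0$, it is independent of $T$.*

Hypothesis (H1) holds for all $U_m$, $1\le m\le\infty$, with $c_0=1$ and $M_0=\max(1,1/|\Omega|)$. If $\varrho_0\le1$, then $A\le\log|\Omega|$ for all $m$. The estimate is then uniform from linear diffusion up to the incompressible limit.

Hypothesis (H2) holds, for example, for bounded data when $\nabla V\cdot n\ge0$ and $W$ is radial and nondecreasing. It gives an estimate that is uniform as the diffusion vanishes. Under (H2), superlinearity is no restriction. Indeed, the discrete solutions are bounded by a constant $M$ independent of $U$ (Lemma 4). Adding $((s-M)^+)^2$ to $U$ therefore changes neither them nor the equation solved by their limit. This covers $U=0$ and fast diffusion in McCann's range.

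**Theorem 2.** *Let $U=U_m$ with $1\le m<\infty$. Every solution of the variational scheme satisfies*

$$\max_{n\tau\le T}W_2(\rho^n,\varrho_{n\tau})\le C\begin{cases}h^{1/2}+\tau^{1/4},&1\le m\le2,\\ (h+\tau)^{1/(2m-2)}+\tau^{1/4},&m>2,\end{cases}$$

*where $C$ now also depends on $m$. For these energies, both schemes converge strongly in $L^1((0,T)\times\Omega)$ as $h,\tau\to0$.*

I do not know whether the exponents in Theorem 2 are optimal. Part (b) of the next theorem shows that some dependence on the degeneracy is unavoidable for (L).

**Theorem 3.** *Let $\Omega=(0,4)$, $V=-x$, $W=0$ and $U=((s-4)^+)^2$, so that (H1) holds. Let $\tau=1/N$.*

*(a) There is $c>0$ with the following property. On a uniform mesh with $h$ small and $\tau^2\le h$, there are a datum $\varrho_0\le2$ and a solution of (E) such that $W_2(\rho^N,\varrho_1)\ge c(\sqrt h+\sqrt\tau)$.*

*(b) Let $\varrho_0=\mathbf 1_{(0,1)}$. There are meshes with $\zeta$ fixed and $h=6\tau/5\to0$ on which the solution of (L) satisfies $W_2(\rho^N,\varrho_1)\to1/15$.*

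By (a), neither exponent in Theorem 1 can be increased.

## 3. Basic estimates

Constants $C$, including those in $O(\cdot)$, have the dependence stated in the theorems. Since $W_2\le\operatorname{diam}\Omega$, we may assume that $\tau$ is small. In Sections 3–7, scheme (L) is considered only for $U=U_m$ with $m<\infty$. We often drop the index $n$.

Write $[g]_\sigma=|g_K-g_L|$ and $\operatorname{TV}(g)=\sum_\sigma|\sigma|[g]_\sigma$. The divergence theorem gives

$$\sum_{\sigma\subset\partial K}|\sigma|n_{K\sigma}=0,\qquad \sum_{\sigma\subset\partial K}|\sigma|(z\cdot n_{K\sigma})(x_\sigma-x_K)=|K|z\quad(z\in\mathbb R^d).\tag{5}$$

For piecewise constant $g\ge0$, the trace inequality in $BV(\Omega)$ reads

$$\int_{\partial\Omega}g\le C\big(\|g\|_{L^1}+\operatorname{TV}(g)\big).\tag{6}$$

Define

$$J(f,g)=\sum_Kf_K\sum_La_\sigma(\phi_K-\phi_L)^+(g_L-g_K),\qquad D=\sum_K|K|\rho_Kw_K^2=-J(\rho,\phi).$$

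Then (4) says that, for every vector $g$,

$$\sum_K|K|(\rho_K^n-\rho_K^{n-1})g_K=\tau J(\rho^n,g).\tag{7}$$

By (3) and Cauchy–Schwarz,

$$\sum_L|\sigma|d_\sigma\le C|K|,\qquad \sum_L|\sigma|(\phi_K-\phi_L)^+\le C|K|w_K.\tag{8}$$

To treat both schemes together, put $p_K=\phi_K-\Phi_K$ and define $r$ and $f$ as follows.

- For (E), let $r=0$ and $f=\rho$.
- For (L), let $r_K=\tau w_K^2/2$, and let $f_K$ be the unique number with $p_K\in\partial U(f_K)$.

In both cases $0\le f\le\rho$, $p_K\in\partial U(f_K)$ and $p_K+r_K\in\partial U(\rho_K)$. The pressure $P_K=f_Kp_K-U(f_K)=U^*(p_K)$ is nonnegative. By convexity of $U^*$,

$$f_L(p_K-p_L)\le P_K-P_L\le f_K(p_K-p_L).\tag{9}$$

Finally, Taylor's formula, (3) and (5) give

$$\sum_La_\sigma(\Phi_L-\Phi_K)=-\sum_{\sigma\subset\partial K\cap\partial\Omega}|\sigma|\,\nabla\Phi(x_\sigma)\cdot n_{K\sigma}+O(|K|).\tag{10}$$

**Lemma 4.** *The following hold for $n\tau\le T$. Under (H1) the constants do not depend on $T$.*

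*(a) We have $\|\nabla\Phi^n-\nabla\Phi[\mu^n]\|_{L^\infty(\Omega)}\le C\tau\sqrt{D_n}$, $\ \sum_n\tau D_n\le C$, and $\mathcal U(\rho^n)\le|\Omega|U(1/|\Omega|)+C$.*

*(b) For some $M\le C$, we have $\operatorname{TV}(P)+\operatorname{TV}(\max(f,M))\le C(1+\sqrt{D_n})$.*

*(c) The entropy $H_n=\int\rho^n\log\rho^n$ satisfies $|H_n|\le C$.*

*Proof.* (a) By (7) and (8),

$$\Big|\int g\,d(\mu^n-\mu^{n-1})\Big|\le C\tau\operatorname{Lip}(g)\sqrt{D_n}.$$

Taking $g=\partial_iW(x-\cdot)$ shows that $\Phi[\mu^n]-\Phi[\mu^{n-1}]$ is $C\tau\sqrt{D_n}$-Lipschitz. This gives the first claim. Since $\mathcal F$ is quadratic, it also gives

$$\mathcal F(\mu^n)-\mathcal F(\mu^{n-1})=\int\Phi^nd(\mu^n-\mu^{n-1})+O(\tau^2D_n).$$

By convexity of $U$, the increment of $\mathcal U(\rho^n)+\mathcal F(\mu^n)$ is therefore at most

$$\sum_K|K|(\rho_K^n-\rho_K^{n-1})(\phi_K+r_K)+C\tau^2D_n\le-\tau D_n+\frac\tau2D_n+C\tau^2D_n\le-\frac\tau4D_n .$$

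Now sum over $n$. The functional $\mathcal F$ is bounded, and Jensen's inequality gives $\mathcal U(\rho^0)\le\mathcal U(\varrho_0)$ and $\mathcal U\ge|\Omega|U(1/|\Omega|)$. This proves (a).

(b), (c) If $p_K\ge p_L$, then (9) gives $[P]_\sigma\le\rho_K((\phi_K-\phi_L)^++Cd_\sigma)$. Hence $\operatorname{TV}(P)\le C(1+\sqrt D)$ by (8).

Assume (H1) and take $M=M_0$. On the part of the graph of $\partial U$ where $s\ge M$, we have $dP=s\,dp\ge c_0\,ds$. Thus $c_0[\max(f,M)]_\sigma\le[P]_\sigma$, which proves (b).

Let $\hat U\ge0$ be $U$ minus a supporting line at $1/|\Omega|$. By (a), $\int\hat U(\rho^n)\le C$. By (H1), $\hat U(s)\ge c_0(s\log(s/M)-s+M)$ for $s\ge M$. This proves (c).

Assume instead (H2), for scheme (E). Among the cells maximizing $\rho_K^n$, choose one maximizing $p_K$. By monotonicity of $\partial U$, we have $p_K\ge p_L$ for every $L$. Each outgoing flux in (4) is then at least

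$$a_\sigma\rho_K(\phi_K-\phi_L)\ge a_\sigma\rho_K(\Phi_K-\Phi_L).$$

By (10) and (H2), $(1-C\tau)\max\rho^n\le\max\rho^{n-1}$. Hence $\rho^n\le M:=M_0e^{CT}$, and (b) and (c) follow. ∎

*Existence for (E).* If $U\in C^1[0,\infty)$, freezing $\phi$ makes (4) a linear system with an M-matrix, and Brouwer's theorem gives a solution.

In general, apply this to the Moreau envelopes $U_j$ of $U$. For a fixed mesh and time step, testing with $\phi$ bounds $D$, and hence $\rho_K((p_K-p_L)^+)^2$, uniformly in $j$. The values $p_K$ are bounded above in cells with $\rho_K\le1/|\Omega|$. This bound propagates to the other cells from neighbour to neighbour.

If $U'(0+)$ is finite, $p$ is also bounded below. Otherwise, for large $j$, a lower bound on $p_K$ gives a positive lower bound on $\rho_K$, and hence a lower bound on the neighbouring $p_L$. We start this argument from a cell with $\rho_K\ge1/|\Omega|$. Thus $p$ is bounded, and a subsequence converges to a solution.

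## 4. The flux tested against a Kantorovich potential

Fix $n\ge1$ and $\nu\in\mathcal P$ of finite energy. By Kantorovich duality there are numbers $\psi_K$ such that, with $\psi^c(y)=\min_K(\frac12|x_K-y|^2-\psi_K)$,

$$\tfrac12W_2^2(\mu^n,\nu)=\sum_K|K|\rho_K\psi_K+\int\psi^cd\nu .$$

The Laguerre cell $Y_K$ is the compact convex set of points of $\overline\Omega$ where the minimum is attained at $K$. These cells overlap in null sets, and $\nu(Y_K)=|K|\rho_K$. The optimal plan sends $Y_K$ to $x_K$. If $Y_K$ is empty, we raise $\psi_K$ until it first becomes nonempty. This changes neither $\psi^c$ nor the properties just listed.

The pair $(\psi,\psi^c)$ is also admissible for $(\mu^{n-1},\nu)$. Hence (7) gives

$$\tfrac12W_2^2(\mu^n,\nu)-\tfrac12W_2^2(\mu^{n-1},\nu)\le\tau J(\rho,\psi).\tag{11}$$

Let $y_K$ be the $\nu$-barycentre of $Y_K$, or any point of $Y_K$ if $\rho_K=0$. Put

$$\xi_K=x_K-y_K,\qquad s_K=(|Y_K|/|K|)^{1/d},\qquad u_K=\tfrac12|x_K|^2-\psi_K .$$

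Jensen's inequality gives

$$\sum_K|K|\rho_K|\xi_K|^2\le W_2^2(\mu^n,\nu).\tag{12}$$

By the definition of $Y_K$,

$$y\cdot(x_{K'}-x_K)\le u_{K'}-u_K\qquad\text{for all }y\in Y_K\text{ and all cells }K'.\tag{13}$$

Set $\ell_{K\sigma}=(u_L-u_K)/d_\sigma$ for $\sigma=K|L$, and $\ell_{K\sigma}=x_\sigma\cdot n_{K\sigma}$ for $\sigma\subset\partial\Omega$. By (13) and the convexity of $\Omega$,

$$y\cdot n_{K\sigma}\le\ell_{K\sigma}\qquad\text{for all }y\in Y_K\text{ and all }\sigma\subset\partial K.\tag{14}$$

For $\sigma=K|L$, this gives $y_K\cdot n_{K\sigma}\le\ell_{K\sigma}\le y_L\cdot n_{K\sigma}$. Thus $|\ell_{K\sigma}|\le C$, and

$$\xi_L\cdot n_{K\sigma}-\frac{d_\sigma}2\;\le\;\frac{\psi_L-\psi_K}{d_\sigma}=\frac{x_K+x_L}2\cdot n_{K\sigma}-\ell_{K\sigma}\;\le\;\xi_K\cdot n_{K\sigma}+\frac{d_\sigma}2.\tag{15}$$

The next lemma contains discrete forms of two inequalities for convex functions: $\Delta u\ge d(\det D^2u)^{1/d}$ and $|D^2u|\le\Delta u$.

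**Lemma 5.** *Let $\omega_K=\sum_{\sigma\subset\partial K}|\sigma|\ell_{K\sigma}$.*

*(a) For every cell, $\omega_K\ge d\,|K|\,s_K$.*

*(b) For every $g\ge0$, $\ \sum_\sigma|\sigma|\min(g_K,g_L)\,|y_K-y_L|\le C(\|g\|_{L^1}+\operatorname{TV}(g))$.*

*Proof.* (a) Minkowski's first inequality [21, Theorem 7.2.1] states that, for a convex polytope $K$ and a nonempty compact convex set $Y$,

$$\sum_{\sigma\subset\partial K}|\sigma|\max_{y\in Y}y\cdot n_{K\sigma}\ge d\,|K|^{1-1/d}|Y|^{1/d}.$$

Apply it to $Y_K$ and use (14).

(b) Put $\delta_{K\sigma}=\ell_{K\sigma}-y_K\cdot n_{K\sigma}\ge0$. By (5), $\omega_K=\sum_{\sigma\subset\partial K}|\sigma|\delta_{K\sigma}$.

Fix $\sigma=K|L$ and let $z=y_L-y_K$. For an interior face $\sigma'=K|K'$, inequality (13) for the cell $L$ gives

$$y_L\cdot(x_{K'}-x_K)\le u_{K'}-u_L-y_L\cdot(x_K-x_L)=d_{\sigma'}\ell_{K\sigma'}+d_\sigma\delta_{L\sigma}.$$

Hence $z\cdot n_{K\sigma'}\le\delta_{K\sigma'}+\zeta^2\delta_{L\sigma}$. The same bound holds for boundary faces $\sigma'$, because $y_L\in\overline\Omega$. Using both identities in (5),

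$$|K||z|\le Ch_K\sum_{\sigma'\subset\partial K}|\sigma'||z\cdot n_{K\sigma'}|=2Ch_K\sum_{\sigma'\subset\partial K}|\sigma'|(z\cdot n_{K\sigma'})^+ .$$

With (3), this yields $|z|\le C(\omega_K/|\partial K|+\delta_{L\sigma})$. The sum in (b) is therefore at most $C\sum_Kg_K\omega_K$. Finally,

$$\sum_Kg_K\omega_K\le\sum_\sigma|\sigma|(g_K-g_L)\ell_{K\sigma}+C\int_{\partial\Omega}g,$$

and (6) concludes the proof. ∎

Put $X_\sigma=|\xi_K|+|\xi_L|+d_\sigma\le C$ and

$$R=\sum_\sigma|\sigma|\,[f]_\sigma\big([p]_\sigma+[\Phi]_\sigma\big)X_\sigma .$$

**Lemma 6.** *For both schemes,*

$$J(f,\psi)\le d\sum_K|K|P_K(1-s_K)-\sum_K|K|f_K\nabla\Phi(x_K)\cdot\xi_K+CR+Ch(1+\sqrt D).$$

*Proof.* We have $J(f,\psi)=\sum_\sigma a_\sigma f_\sigma(\phi_K-\phi_L)(\psi_L-\psi_K)$, where $f_\sigma\in\{f_K,f_L\}$ is the upstream value. Let $\underline f_\sigma=\min(f_K,f_L)$. By (9),

$$\big|f_\sigma(\phi_K-\phi_L)-(P_K-P_L)-\underline f_\sigma(\Phi_K-\Phi_L)\big|\le[f]_\sigma([p]_\sigma+[\Phi]_\sigma).$$

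By (15), $[\psi]_\sigma\le d_\sigma X_\sigma$. Therefore $J(f,\psi)\le J_1+J_2+R$, where

$$J_1=\sum_\sigma a_\sigma(P_K-P_L)(\psi_L-\psi_K),\qquad J_2=\sum_\sigma a_\sigma\underline f_\sigma(\Phi_K-\Phi_L)(\psi_L-\psi_K).$$

*Diffusion term.* Insert the identity in (15) into $J_1$. Replacing $(x_K+x_L)/2$ by $x_\sigma$ costs $O(h\operatorname{TV}(P))$. The quantity $x_\sigma\cdot n_{K\sigma}-\ell_{K\sigma}$ is antisymmetric across interior faces and vanishes on boundary faces. Also, $\sum_{\sigma\subset\partial K}|\sigma|x_\sigma\cdot n_{K\sigma}=d|K|$. Summing by cells gives

$$J_1=\sum_KP_K(d|K|-\omega_K)+O(h\operatorname{TV}(P)).$$

Since $P\ge0$, Lemmas 5(a) and 4(b) give the required bound.

*Drift term.* We have $|\xi_K-\xi_L|\le|y_K-y_L|+d_\sigma$. The two bounds in (15) therefore give

$$\psi_L-\psi_K=\xi_K\cdot(x_\sigma-x_K)-\xi_L\cdot(x_\sigma-x_L)+O\big(d_\sigma|y_K-y_L|+d_\sigma^2\big).$$

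Estimate the contribution of the remainder by (8), Lemma 5(b) with $g=\max(f,M)$, and Lemma 4(b). This gives

$$J_2=\sum_K\sum_L|\sigma|\,\underline f_\sigma\frac{\Phi_K-\Phi_L}{d_\sigma}\,\xi_K\cdot(x_\sigma-x_K)+O\big(h(1+\sqrt D)\big).$$

We make three changes in this sum.

1. Replace $\underline f_\sigma$ by $f_K$. This costs $O(R)$.
2. Replace $(\Phi_K-\Phi_L)/d_\sigma$ by $-\nabla\Phi(x_K)\cdot n_{K\sigma}$. This costs $O(\sum_Kf_K|\partial K|h_K^2)=O(h)$.
3. Add the boundary faces. This costs $O(h\int_{\partial\Omega}f)=O(h(1+\sqrt D))$, by (6) and Lemma 4(b).

By (5), the resulting sum equals $-\sum_K|K|f_K\nabla\Phi(x_K)\cdot\xi_K$. ∎

We now relate the two main terms in Lemma 6 to the energy. By McCann's condition, $s\mapsto s^dU(f_K/s^d)$ is convex. It lies above the smooth function $f_Kp_K-s^dP_K$ and touches it at $s=1$. Hence

$$d\,P_K(1-s)\le s^dU(f_K/s^d)-U(f_K)\qquad(s>0).\tag{16}$$

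If $\rho_K>0$, then $s_K>0$, and Jensen's inequality gives

$$|K|\,s_K^d\,U(\rho_K/s_K^d)\le\int_{Y_K}U(\nu).\tag{17}$$

If $\rho_K=0$, then $P_K=U(\rho_K)=\int_{Y_K}U(\nu)=0$. Finally, (2) for the optimal plan and Lemma 4(a) give

$$-\sum_K|K|\rho_K\nabla\Phi(x_K)\cdot\xi_K\le\mathcal F(\nu)-\mathcal F(\rho^n)-\frac\lambda2W_2^2(\mu^n,\nu)+C(h+\tau\sqrt D).\tag{18}$$

Here we used $W_2(\mu^n,\rho^n)\le Ch$ to replace $\mathcal F(\mu^n)$ by $\mathcal F(\rho^n)$.

## 5. Comparison with the exact flow

We use the following facts from [1, Theorems 8.4.7 and 11.2.1, Section 10.1.1]. The flow has a velocity $v_t$ in the $L^2(\varrho_t)$-closure of smooth gradients, and

$$\mathcal E(\varrho_a)-\mathcal E(\varrho_b)=\int_a^b\|v_t\|^2dt,\qquad W_2(\varrho_a,\varrho_b)\le\int_a^b\|v_t\|\,dt,$$

where the norms are those of $L^2(\varrho_t)$. Let $S_t^\nu$ be the optimal map from $\varrho_t$ to $\nu$. For almost every $t$ and all $\nu$,

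$$\mathcal E(\nu)\ge\mathcal E(\varrho_t)-\int v_t\cdot(S_t^\nu-\mathrm{id})\,d\varrho_t+\frac\lambda2W_2^2(\varrho_t,\nu).\tag{19}$$

For each $\mu$ and almost every $t$,

$$\frac d{dt}\frac12W_2^2(\varrho_t,\mu)=\int v_t\cdot(\mathrm{id}-S_t^\mu)\,d\varrho_t.\tag{20}$$

The usual evolution variational inequality gives no information at $\mu^n$, whose energy is infinite. The next lemma measures the distance to one measure and the energy of a nearby one.

**Lemma 7.** *Let $\mu,\nu\in\mathcal P$ with $\mathcal E(\nu)<\infty$. For $0\le a<b$,*

$$\frac12W_2^2(\varrho_t,\mu)\Big|_{t=a}^{t=b}\le\int_a^b\Big(\mathcal E(\nu)-\mathcal E(\varrho_t)-\frac\lambda2W_2^2(\varrho_t,\mu)+(C+\|v_t\|)W_2(\mu,\nu)\Big)dt.$$

*Proof.* Both sides are continuous in $\mu$, so we may assume that $\mu$ has a density. Fix $t$ at which (19) and (20) hold. Let $T_0$ and $T_1$ be the optimal maps from $\mu$ to $\varrho_t$ and to $\nu$. Put $T_\theta=(1-\theta)T_0+\theta T_1$ and $\nu_\theta=(T_\theta)_\#\mu$.

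The functional $\mathcal U$ is convex along this generalized geodesic. This follows from McCann's change of variables formula and the concavity of $(\det DT_\theta)^{1/d}$; see [15] and the proof of [1, Proposition 9.3.9]. Together with (2), it gives

$$\mathcal E(\nu_\theta)\le(1-\theta)\mathcal E(\varrho_t)+\theta\mathcal E(\nu)-\frac\lambda2\theta(1-\theta)\|T_1-T_0\|_{L^2(\mu)}^2 .$$

We have $\|S_t^{\nu_\theta}-\mathrm{id}\|_{L^2(\varrho_t)}\le C\theta$. For smooth $g$, expand $\int g\,d(\nu_\theta-\varrho_t)$ to first order, once using $S_t^{\nu_\theta}$ and once using $T_\theta$. This shows that

$$\lim_{\theta\to0}\frac1\theta\int\nabla g\cdot(S_t^{\nu_\theta}-\mathrm{id})\,d\varrho_t=\int\nabla g(T_0)\cdot(T_1-T_0)\,d\mu .$$

By density, the same holds with $v_t$ in place of $\nabla g$. Apply (19) to $\nu_\theta$, divide by $\theta$, and let $\theta\to0$:

$$\int v_t(T_0)\cdot(T_0-T_1)\,d\mu\le\mathcal E(\nu)-\mathcal E(\varrho_t)-\frac\lambda2\|T_1-T_0\|^2_{L^2(\mu)}.$$

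Replacing $T_1$ by the identity on both sides costs at most $(C+\|v_t\|)W_2(\mu,\nu)$. The left side then becomes (20). Integrating in time proves the lemma. ∎

**Proposition 8.** *Let $\varepsilon\in(0,1]$ and $\eta_n\ge0$. Suppose that, for every $\nu$ of finite energy,*

$$\frac{W_2^2(\mu^n,\nu)-W_2^2(\mu^{n-1},\nu)}{2\tau}+\frac{\lambda-\varepsilon}2W_2^2(\mu^n,\nu)\le\mathcal E(\nu)-\mathcal E(\rho^n)+\eta_n.\tag{21}$$

*Put $E_n=W_2^2(\mu^n,\varrho_{n\tau})$ and $\Delta_n=\mathcal E(\varrho_{(n-1)\tau})-\mathcal E(\varrho_{n\tau})$. Then*

$$\big(1+2\tau(\lambda-\varepsilon)\big)E_n\le E_{n-1}+2\tau\eta_n+C_\varepsilon(h+\tau)(\tau+\Delta_n).\tag{22}$$

*In particular, if (21) holds whenever $n\tau\le T$, then*

$$\max_{n\tau\le T}W_2^2(\rho^n,\varrho_{n\tau})\le C_\varepsilon\Big(h+\tau+\sum_{n\tau\le T}\tau\eta_n\Big).\tag{23}$$

*Proof.* Multiply (21), with $\nu=\varrho_{(n-1)\tau}$, by $\tau$. Add Lemma 7 on $[(n-1)\tau,n\tau]$, with $\mu=\mu^n$ and $\nu=\rho^n$.

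The distance increments add up to $(E_n-E_{n-1})/2$. The terms $\mathcal E(\rho^n)$ cancel, and the remaining energies contribute at most $\tau\Delta_n$. The last term of Lemma 7 contributes at most $Ch(\tau+\Delta_n)$.

For $t$ in this interval, $W_2^2(\varrho_t,\varrho_{n\tau})\le\tau\Delta_n$. Hence

$$|W_2^2(\mu^n,\varrho_t)-E_n|\le\frac{\varepsilon}{2|\lambda|+1}E_n+C_\varepsilon\tau\Delta_n .$$

This gives (22). Since $\sum_n\Delta_n\le C$, $E_0\le Ch^2$ and $W_2(\mu^n,\rho^n)\le Ch$, the discrete Gronwall lemma gives (23). ∎

## 6. Proof of Theorem 1

For (E) we have $f=\rho$. Combining (11), Lemma 6 and (16)–(18) gives

$$\frac{W_2^2(\mu^n,\nu)-W_2^2(\mu^{n-1},\nu)}{2\tau}+\frac\lambda2W_2^2(\mu^n,\nu)\le\mathcal E(\nu)-\mathcal E(\rho^n)+CR+C(h+\tau)(1+D_n).\tag{24}$$

It remains to control $R$. We use the dissipation of the Boltzmann entropy, in the spirit of the weak BV estimates of [8, 20]. Let $\overline\rho_\sigma$ and $\underline\rho_\sigma$ be the larger and the smaller of $\rho_K,\rho_L$. With the convention $0/0=0$, put

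$$I_n=\sum_\sigma a_\sigma\Big([\rho]_\sigma[p]_\sigma+[\Phi]_\sigma\frac{[\rho]_\sigma^2}{\overline\rho_\sigma}\Big).$$

**Step 1. We show that**

$$\tau I_n\le2(H_{n-1}-H_n)+C\tau(1+D_n).\tag{25}$$

If $\rho_K^n=0$, then (4) forces $\rho_K^{n-1}=0$ and zero flux through every face of $K$. We may therefore test (7) with $g=\log\rho^n$, assigning arbitrary values on empty cells.

Orient each face so that $\phi_K\ge\phi_L$. Taylor's formula for $s\log s$ gives

$$(\phi_K-\phi_L)\rho_K(g_K-g_L)\ge(\phi_K-\phi_L)\Big(\rho_K-\rho_L+\frac{[\rho]_\sigma^2}{2\overline\rho_\sigma}\Big).$$

This also holds when one of the two cells is empty: the left side is then zero and the right side is nonpositive.

Since $\partial U$ is monotone, $(p_K-p_L)(\rho_K-\rho_L)=[p]_\sigma[\rho]_\sigma$. By convexity of the entropy and conservation of mass,

$$\frac{H_n-H_{n-1}}\tau+\sum_\sigma a_\sigma\Big([\rho]_\sigma[p]_\sigma+[\phi]_\sigma\frac{[\rho]_\sigma^2}{2\overline\rho_\sigma}\Big)\le\sum_K\rho_K\sum_La_\sigma(\Phi_L-\Phi_K).$$

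The right side is at most $C(1+\sqrt{D_n})$, by (10), (6) and Lemma 4(b). The sum on the left is at least $I_n/2$, because $[\Phi]_\sigma\le[\phi]_\sigma+[p]_\sigma$ and $[\rho]_\sigma\le\overline\rho_\sigma$. This proves (25).

**Step 2. We show that, for every $\varepsilon'\in(0,1]$,**

$$R\le C\varepsilon'W_2^2(\mu^n,\nu)+\frac{Ch}{\varepsilon'}(1+I_n).\tag{26}$$

Recall that $|\sigma|=a_\sigma d_\sigma$ and $X_\sigma\le C$. The terms of $R$ containing $[p]_\sigma$ therefore sum to at most $ChI_n$. So do the terms containing $[\Phi]_\sigma$ on faces where $\overline\rho_\sigma>2\underline\rho_\sigma$, since there $[\rho]_\sigma\le2[\rho]_\sigma^2/\overline\rho_\sigma$.

On the other faces, Young's inequality and $[\Phi]_\sigma\le Cd_\sigma$ give

$$|\sigma|[\rho]_\sigma[\Phi]_\sigma X_\sigma\le\frac{d_\sigma}{\varepsilon'}a_\sigma[\Phi]_\sigma\frac{[\rho]_\sigma^2}{\overline\rho_\sigma}+C\varepsilon'|\sigma|d_\sigma\underline\rho_\sigma X_\sigma^2 .$$

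By (8) and (12), $\sum_\sigma|\sigma|d_\sigma\underline\rho_\sigma X_\sigma^2\le C(W_2^2(\mu^n,\nu)+h^2)$. This proves (26).

**Step 3. Conclusion.** By (24) and (26), inequality (21) holds for every $\varepsilon\in(0,1]$, with

$$\eta_n=C_\varepsilon(h+\tau)(1+D_n+I_n).$$

Lemma 4 and (25) give $\sum_{n\tau\le T}\tau\eta_n\le C_\varepsilon(h+\tau)$. Now (23) proves the estimate on $[0,T]$.

Suppose that (H1) holds and $\lambda>0$, and take $\varepsilon=\min(1,\lambda/2)$. The constants in Lemma 4, (22) and (25) do not depend on $T$. The source terms in (22) therefore sum to at most $C(h+\tau)$ over any $\lceil1/\tau\rceil$ consecutive steps. The factor on the left of (22) is at least $1+\lambda\tau$. Summing a geometric series gives $\sup_nE_n\le C(h+\tau)$. ∎

## 7. Proof of Theorem 2

We now consider (L). For $m>1$ put $\alpha=1/(m-1)$. Then

$$f=e^p=\rho e^{-r}\quad(m=1),\qquad f=\Big(\frac{m-1}m\,p^+\Big)^{\alpha}\quad(m>1).$$

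**Step 1. Reduction to two remainders.** We claim that, in every cell and for all $s>0$,

$$d\,P(1-s)\le s^dU(\rho/s^d)-U(\rho)+C\rho r.\tag{27}$$

For $m=1$, this follows from $e^{-r}(1-s)+\log s\le r$. For $m>1$, the right side of (16) is at most $s^dU(\rho/s^d)-U(f)$, because $U$ is increasing. Moreover, $U(\rho)-U(f)=\alpha(\rho^m-f^m)\le\alpha\rho r$, by (9) applied to the pairs $(\rho,p+r)$ and $(f,p)$. This proves (27).

Define

$$Z_n=\sum_K|K|(\rho_K-f_K)(1+w_K),\qquad R_n'=\sum_\sigma|\sigma|[f]_\sigma([p]_\sigma+d_\sigma).$$

We have $R\le CR_n'$ and $\sum_K|K|\rho_Kr_K=\tau D_n/2$. By (8) and (15), $J(\rho-f,\psi)\le CZ_n$. Replacing $f$ by $\rho$ in the drift term of Lemma 6 also costs at most $CZ_n$. Thus (11), Lemma 6, (27), (17) and (18) give (21) with

$$\eta_n=C\big((h+\tau)(1+D_n)+R_n'+Z_n\big).\tag{28}$$

Orient each face so that $p_K\ge p_L$, and put $B_\sigma=(\phi_K-\phi_L)^++d_\sigma$. Then $[p]_\sigma+d_\sigma\le CB_\sigma$. The sum of $a_\sigma B_\sigma^2$ over the faces oriented away from $K$ is at most $C|K|(1+w_K^2)$.

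**Step 2. The case $m=1$.** Here $[f]_\sigma\le f_K[p]_\sigma$, so $R_n'\le Ch(1+D_n)$. Also $\rho-f\le\rho\min(1,r)\le\sqrt\tau\,\rho w$, so $Z_n\le C\sqrt\tau(1+D_n)$. The estimate follows from (23), (28) and Lemma 4(a).

**Step 3. A weighted dissipation estimate for $m>1$.** Let $\tau\le\kappa\le h+\tau$ and $\gamma\in\{\frac12,1\}$. Put

$$\chi(z)=\Big(\frac\kappa{\kappa+z^+}\Big)^\gamma,\qquad Q_n(\kappa,\gamma)=\sum_K|K|\rho_K(1+w_K^2)\chi(p_K).$$

We claim that

$$\sum_{n\tau\le T}\tau Q_n(\kappa,\gamma)\le C(\kappa^\gamma+\kappa^\alpha).\tag{29}$$

The function $g(z)=\int_1^z\chi$ is concave and increasing, and $G(s)=\int_0^sg(U'(t))\,dt$ is convex. For $z>0$ we have $|g(z)|\le\kappa^\gamma(z+|\log z|)$. Hence $|G(s)|\le C\kappa^\gamma(1+s^m)$, and Lemma 4(a) gives $|\int G(\rho^n)|\le C\kappa^\gamma$.

Since $0\le g(p+r)-g(p)\le r\chi(p)$, convexity of $G$ and (7) give

$$\int G(\rho^n)-\int G(\rho^{n-1})\le\tau J(\rho,g(p))+\sum_K|K|\rho_Kr_K\chi(p_K).$$

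By concavity, $g(p_L)-g(p_K)\le\chi(p_K)(\phi_L-\phi_K+Cd_\sigma)$. By (8), the right side above is therefore at most

$$\tau\sum_K|K|\rho_K\chi(p_K)\big(-\tfrac12w_K^2+Cw_K\big)\le-\frac\tau4Q_n+C\tau\sum_{K:\,w_K\le C_1}|K|\rho_K\chi(p_K)$$

for a suitable constant $C_1$.

Where $w_K\le C_1$, we have $U'(\rho_K)\le p_K^++C\kappa$. In these cells,

$$\rho_K\chi(p_K)\le C\rho_K\Big(\frac\kappa{\kappa+\rho_K^{m-1}}\Big)^\gamma\le C\big(\kappa^\alpha+\kappa^\gamma(1+\rho_K)\big).$$

The last bound is clear for $\rho_K\le\kappa^\alpha$ and for $\rho_K\ge1$. Between these values, $\kappa^\gamma\rho_K^{1-\gamma(m-1)}$ is monotone in $\rho_K$, with endpoint values $\kappa^\alpha$ and $\kappa^\gamma$. Summing over $n$ proves (29).

**Step 4. The remainders for $m>1$.** We use the elementary inequalities

$$1-((1-x)^+)^\alpha\le C\min(1,x),\qquad \min\Big(1,\frac xy\Big)\le\frac{x+z}{y+z}\qquad(x\ge0,\ y,z>0).$$

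On an oriented face, $[f]_\sigma=0$ if $p_K\le0$. Otherwise $[f]_\sigma\le Cf_KB_\sigma/(p_K+d_\sigma)$, and the face contributes at most

$$Ca_\sigma\rho_KB_\sigma^2\,\frac{d_\sigma}{p_K+d_\sigma}$$

to $R_n'$. Hence $R_n'\le CQ_n(h+\tau,1)$.

Similarly, where $\rho>0$ we have $U'(\rho)\ge p^+$, so

$$\rho-f\le C\rho\min\Big(1,\frac r{U'(\rho)}\Big)\le C\rho\Big(\frac{r+\tau}{p^++\tau}\Big)^{1/2}\le C\rho(1+w)\Big(\frac\tau{p^++\tau}\Big)^{1/2}.$$

Hence $Z_n\le CQ_n(\tau,\frac12)$. By (23), (28) and (29), the squared error is at most $C(h+\sqrt\tau+(h+\tau)^\alpha)$. This is the stated estimate.

**Step 5. Strong convergence.** For either scheme, extend $\rho$ and $f$ to piecewise constant functions of time. We have $\|\rho-f\|_{L^1((0,T)\times\Omega)}\le\sum_n\tau Z_n\to0$. Every sequence of discretizations therefore has a subsequence along which $f(t)\rightharpoonup\varrho_t$ for almost every $t$.

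Let $\mathcal K_\Lambda$ be the set of $g\ge0$ such that $\int g\le1$ and $g^m$ has total variation at most $\Lambda$. This set is compact in $L^1(\Omega)$. Hence

$$\mathbf 1_{\{f(t)\in\mathcal K_\Lambda\}}\|f(t)-\varrho_t\|_{L^1}\to0\quad\text{for almost every }t.$$

Since $P=f^m$, Lemma 4 shows that the times with $f(t)\notin\mathcal K_\Lambda$ have measure at most $C/\Lambda$. Apply dominated convergence and then let $\Lambda\to\infty$. ∎

## 8. Proof of Theorem 3

If $\varrho_0\le2$ is supported in $[0,1]$, then $\varrho_t=\varrho_0(\cdot-t)$ for $t\le3$. Indeed, this curve satisfies

$$\frac d{dt}\frac12W_2^2(\varrho_t,\nu)=\mathcal F(\nu)-\mathcal F(\varrho_t)\le\mathcal E(\nu)-\mathcal E(\varrho_t)$$

for all $\nu$, which characterizes the gradient flow.

In both examples the centres are the cell midpoints, and $d_\sigma=\delta$ is constant. We construct solutions with $\rho^n\le4$, so that $U'(\rho^n)=0$. The potential $\phi$ is then independent of $n$, and the velocities $c_K=(\phi_K-\phi_{K+1})/\delta$ will be positive.

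Consider the Markov chain that jumps from $K$ to $K+1$ at rate $c_K/|K|$ and stops in the last cell. Equation (4) says that $\mu^n$ is its law at an independent random time, equal to a sum of $n$ independent exponential variables of mean $\tau$. The time needed to cross a block of cells is also a sum of independent exponential variables, with means $|K|/c_K=O(h)$. By Chernoff's bound, each of these sums deviates from its mean by a fixed amount with probability $O(e^{-c/(h+\tau)})$.

In both examples the mean time needed to reach the last cell exceeds $2$. Since $\tau^2\le h$, that cell has mass $o(h)$ for $n\le N$. So $\rho^n\le4$ only needs to be checked in the other cells.

**(a)** Here $\delta=h$ and $\phi_K=-x_K$, so $c_K=1$. Take

$$\varrho_0=(1+\cos kx)\mathbf 1_{(0,1)},\qquad k=2\pi\big\lceil(h+\tau)^{-1/2}\big\rceil .$$

The maximum principle gives $\rho^n\le2$ outside the last cell.

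We have $|\int e^{ikx}d\varrho_t|=\frac12$, $kh\to0$ and $k^2(h+\tau)\to4\pi^2$. On the infinite lattice, one step of the scheme divides $\int e^{ikx}d\mu^n$ by $1+\frac\tau h(1-e^{ikh})$. The squared modulus of this number is

$$1+2\frac\tau h\Big(1+\frac\tau h\Big)(1-\cos kh)=1+(4\pi^2+o(1))\tau .$$

Stopping in the last cell changes the integral by $o(1)$. Hence $|\int e^{ikx}\rho^Ndx|\to\frac12e^{-2\pi^2}$. Since $e^{ikx}$ is $k$-Lipschitz,

$$W_2(\rho^N,\varrho_1)\ge W_1(\rho^N,\varrho_1)\ge\frac1{4k}$$

for small $h$. This proves (a).

**(b)** Let $N$ be even and $\delta=4\tau/5$. Take cells of alternating lengths $\delta/2$ and $3\delta/2$. Put $b_K=\tau/(2|K|)$, which equals $5/4$ on short cells and $5/12$ on long cells. With $U'(\rho)=0$, subtracting consecutive equations of (L) gives

$$c_K+b_Kc_K^2=1+b_{K+1}c_{K+1}^2,$$

with $c_K=0$ in the last cell. Solving from right to left determines $\phi$, and gives $c_K\ge\frac12$ in all other cells.

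The recursion has a periodic solution, with $c_K=4/5$ on short cells and $c_K=6/5$ on long cells. In the variable $z_K=b_Kc_K^2$, the map $z_{K+1}\mapsto z_K$ is increasing. Below the periodic solution its derivative is

$$\frac{2b_Kc_K}{1+2b_Kc_K}\le\frac23 .$$

So $c_K$ stays below the periodic solution and approaches it geometrically away from the right end.

The fluxes $\rho_Kc_K$ obey a maximum principle. This gives $\rho^n\le12/5$ outside the last cell, so we have constructed a solution of (L).

This solution is unique. Indeed, solutions of one step are saddle points of the convex–concave functional in [5, Section 2.3]. Saddle points form a product set, and $\phi$ determines $\rho^n$ through (4).

Away from the right end, the mean time needed to cross two cells, of total length $2\delta$, is asymptotically

$$\frac{\delta/2}{4/5}+\frac{3\delta/2}{6/5}=\frac{15}8\,\delta .$$

The chain therefore moves at the limiting speed $16/15$. Hence $\rho^N\rightharpoonup\varrho_0(\cdot-16/15)$, whereas $\varrho_1=\varrho_0(\cdot-1)$. ∎

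The energy in (b) is not strictly convex, while [5] assumes strict convexity. However, on a fixed mesh, adding $\epsilon s^2$ to $U$ changes the discrete and exact solutions arbitrarily little as $\epsilon\to0$. So no estimate for (L) can have the uniformity of Theorem 1, even among strictly convex energies.
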